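\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}

\def\rn{\mathbb{R}^n}
\def\sn{\mathbb{S}^n}
\def\cX{\mathcal{X}}
\def\BMO{\mathrm{BMO}}
\def\bmo{\mathrm{bmo}}
\def\loc{\mathrm{loc}}
\def\ls{\lesssim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Maps Preserving BMO:\\ Reimann's Theorem without Regularity Assumptions
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 30C65; Secondary 42B35, 30L10, 47B33.\endgraf
{\it Key words and phrases}. BMO, composition operator, quasiconformal map, quasisymmetric map,
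John--Nirenberg--Campanato space, doubling measure.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
Let $n\ge2$. In 1974, Reimann proved that a homeomorphism of $\rn$ which preserves BMO is
quasiconformal, provided that it is absolutely continuous on lines and differentiable almost everywhere.
We remove both assumptions, and continuity as well: an injective measurable map of a domain which
preserves BMO agrees almost everywhere with a quasiconformal embedding into $\rn\cup\{\infty\}$.
Its dilatation is at most exponential in the norm of the composition operator, and this order is sharp.
We also prove that a homeomorphism of a doubling metric measure space onto a linearly locally connected
one preserves BMO if and only if it is quasisymmetric and satisfies an $A_\infty$ condition.
This needs neither Ahlfors regularity nor a Poincar\'e inequality. Both proofs rest on the fact that the
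map itself satisfies a packing condition of John--Nirenberg--Campanato type.}
\end{minipage}
\end{center}

\section{Introduction}

The space $\BMO$ of John and Nirenberg \cite{JN} is invariant under many more changes of variable than
its definition suggests. Reimann \cite{R} proved that, for $n\ge2$, every quasiconformal homeomorphism
$g$ of $\rn$ satisfies
\begin{equation}\label{e.main}
\|u\circ g\|_{\BMO(\rn)}\le A\|u\|_{\BMO(\rn)}
\end{equation}
with $A$ independent of $u$. He also proved a converse, assuming in advance that the homeomorphism is
absolutely continuous on lines and differentiable almost everywhere. These assumptions are a large part
of the conclusion, and the converse has been revisited many times. For instance,
Jones \cite{J2} showed that the homeomorphisms of the line which preserve $\BMO$ are exactly the locally
absolutely continuous ones with $|g'|\in A_\infty$;
Astala \cite{A} dispensed with Reimann's assumptions, but required a uniform estimate for the $\BMO$ spaces
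of all subdomains; Gotoh \cite{Go} characterized the measurable maps satisfying \eqref{e.main}
by a density condition on all pairs of measurable sets; Kinnunen et al. \cite{KKMS} extended that criterion
to doubling metric measure spaces; Korte et al. \cite{KMS} proved Reimann's converse on Carnot groups,
again under a differentiability assumption. For related results on $A_\infty$ weights and on isomorphisms
of function spaces, see \cite{U,V}.

A second condition in \cite{JN} replaces the supremum of the mean oscillations by their $\ell^p$ sum over
disjoint cubes. Tao et al. \cite{TYY} combined it with Campanato's scaling and obtained the
John--Nirenberg--Campanato spaces, which in the simplest case are defined by
\begin{equation}\label{e.jnc}
\sup_{\{Q_j\}\ \mathrm{disjoint}}\ \sum_j|Q_j|\left[|Q_j|^{-\alpha}\fint_{Q_j}|f-f_{Q_j}|\right]^p<\infty .
\end{equation}
Sun et al. \cite{SXY} developed the localized theory. In the proof of \cite[Proposition 2.11]{SXY},
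they telescope local approximations of $f$ from a top scale downwards and bound each generation by the
packing condition. For $\alpha>0$, the resulting series converges geometrically.
The link between such conditions and Sobolev spaces goes back to F.~Riesz and to Brudnyi \cite{Br};
see also \cite{FHK}.

To our knowledge, it has remained open, even in the plane, whether \eqref{e.main} alone forces a
homeomorphism to be quasiconformal. The obstacle is that \eqref{e.main} only tells where \emph{most} of a
ball is sent, while quasiconformality concerns the diameter of its image.

In this article, we answer this question affirmatively. We show that an injective map satisfying
\eqref{e.main} \emph{itself} satisfies \eqref{e.jnc} with the conformally invariant indices $p=n$ and
$\alpha=1/n$, once the mean oscillation is replaced by a median oscillation. The missing regularity is then
recovered from this packing condition. The article proceeds as follows.

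In Section \ref{s2}, we attach to each ball $B$ its core, a nearly smallest ball which receives more than
half of $B$, and prove the packing inequality for cores; see Proposition \ref{p.core} below.
The test functions come from Coifman and Rochberg \cite{CR}. The first step, Lemma \ref{l.two}, is a variant
of the necessity of Gotoh's condition.

In Section \ref{s3}, we prove that a homeomorphism between doubling spaces, under a mild connectivity
assumption on the target, preserves $\BMO$ if and only if it is quasisymmetric and satisfies an $A_\infty$
condition; see Theorem \ref{t.metric} below. This contains the theorem of Jones and removes the regularity
assumptions from \cite{R} and \cite{KMS}; see Corollary \ref{c.PI} below. The proof runs a telescoping
argument, resembling that of \cite{SXY}, along a connected set, combined with a logarithmic length--area estimate in the spirit of
Heinonen and Koskela \cite{HK1}.

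In Section \ref{s4}, we treat maps of Euclidean domains which are merely measurable and injective,
and we obtain the sharp order of the dilatation; see Theorem \ref{t.meas} below.

In Section \ref{s5}, we determine the homeomorphisms which preserve the localized space $\bmo(\rn)$, and we
show that those which preserve $A_\infty$ are quasiconformal; see Propositions \ref{p.bmo} and \ref{p.weight} below.

We close with our notation. A ball $B=B(x,r)$ is open and comes with a center and a radius, and
$tB:=B(x,tr)$. The mean of $f$ over $B$ is written $f_B$ or $\fint_Bf$. The \emph{symbol} $C_c(Y)$ stands for the
real continuous functions on $Y$ with compact support. The letters $C$ and $c$ denote positive constants which may
change at each occurrence. We write $a\ls b$ for $a\le Cb$, and $a\sim b$ for $a\ls b\ls a$.

\section{Cores and the packing inequality}\label{s2}

In this section, we introduce the core of a ball and establish its three basic properties.

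A \emph{doubling space} is a complete metric space with more than one point, equipped with a Borel measure
$\mu$ such that $0<\mu(2B)\le C\mu(B)<\infty$ for all balls $B$. Its closed bounded subsets are compact.
Throughout this section, $(Y,d,\nu)$ is a connected doubling space, and $(\cX,d,\mu)$ is either a doubling
space or a domain of $\rn$ with the Lebesgue measure. We put
$$\|f\|_{\BMO(\cX)}:=\sup_{B\subset\cX}\fint_B|f-f_B|\,d\mu .$$
In a domain, a Euclidean ball $B$ is called \emph{interior} if $5B\subset\cX$. In a doubling space, every ball
is called interior. In this section, constants depend only on the doubling constants, or on $n$, and on any
parameter shown as a subscript.

We use the following standard facts. For (i) and (ii), see \cite[Chapter 3]{BB}. Part (iii) is the theorem of
Coifman and Rochberg \cite{CR}, whose proof uses only doubling and the weak type $(1,1)$ of the
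Hardy--Littlewood maximal operator $M$.

\begin{lemma}\label{l.known}
\begin{itemize}
\item[\rm(i)] For any interior ball $B$, nonconstant $f\in\BMO(\cX)$ and $s>0$,
$$\mu(\{x\in B:\ |f(x)-f_B|\ge s\})\le C\mu(B)\exp\left(-cs/\|f\|_{\BMO(\cX)}\right).$$
\item[\rm(ii)] There exist $\kappa>0$ and $Q>1$ with the following properties. If $U$ is a ball of $Y$, $t\ge1$ and
$tU\ne Y$, then $\nu(U)\le Ct^{-\kappa}\nu(tU)$. If $d(y,y')\le r$ and $0<r'\le r$, then
$\nu(B(y',r'))\ge c(r'/r)^Q\nu(B(y,r))$.
\item[\rm(iii)] For any nonzero $f\in L^1(Y)$, $\|\log Mf\|_{\BMO(Y)}\le C$.
\end{itemize}
\end{lemma}

\begin{definition}\label{d.map}
Let $A\in[1,\infty)$. A Borel map $g:\cX\to Y$ is a \emph{$\BMO$-map with constant $A$} if the preimage of
each point has measure zero and
\begin{equation}\label{e.map}
\|u\circ g\|_{\BMO(\cX)}\le A\|u\|_{\BMO(Y)},\qquad\forall\,u\in C_c(Y).
\end{equation}
\end{definition}

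Only continuous functions are tested, so nothing is assumed about preimages of general null sets.
For the rest of this section, $g$ is a $\BMO$-map with constant $A$.

\begin{definition}\label{d.core}
For an interior ball $B$, define a probability measure on $Y$ by
$$\omega_B(E):=\frac{\mu(B\cap g^{-1}(E))}{\mu(B)} .$$
Let $\rho$ be the infimum of the radii of all balls $U\subset Y$ with $\omega_B(U)>1/2$.
We fix a ball $B^*=B(y_B,\rho_B)$ with $\omega_B(B^*)>1/2$ and $\rho_B<2\rho$, and call it the \emph{core} of $B$.
\end{definition}

Any two sets of $\omega_B$-measure greater than $1/2$ intersect. Hence $\rho=0$ would produce an atom of
$\omega_B$, so $\rho>0$ and cores exist. For the same reason,
\begin{equation}\label{e.min}
\omega_B(B(y,r))>\tfrac12\quad\Longrightarrow\quad\rho_B<2r\ \text{ and }\ d(y_B,y)<3r .
\end{equation}
One may regard $y_B$ as a median of $g$ on $B$, and $\rho_B$ as its median oscillation.

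Fix a Borel set $\cX_0\subset\cX$ of full measure. For a Borel set $F\subset\cX$, let $N(y,F)$ be the number
of points in $F\cap\cX_0\cap g^{-1}(y)$. The sets $\{N(\cdot,F)\ge k\}$ are analytic and hence measurable.

\begin{proposition}\label{p.core}
There exists $c\in(0,1]$ such that the following statements hold with $\delta:=c/A$.
\begin{itemize}
\item[\rm(i)] For any interior ball $B$, $t\ge1$ and Borel set $E\subset tB^*$,
$$\omega_B(E)\le C_t\left[\frac{\nu(E)}{\nu(B^*)}\right]^\delta .$$
\item[\rm(ii)] If $B'\subset B$ are interior balls and $\mu(B)\le\Lambda\mu(B')$, then
$$\rho_B+\rho_{B'}+d(y_B,y_{B'})\le e^{C_\Lambda A}\min\{\rho_B,\rho_{B'}\}.$$
\item[\rm(iii)] For any pairwise disjoint interior balls $\{B_j\}_j$,
\begin{equation}\label{e.pack}
\sum_j\nu(B_j^*)\le e^{CA}\int_{\bigcup_jB_j^*}N\Big(y,\bigcup_jB_j\Big)\,d\nu(y).
\end{equation}
\end{itemize}
\end{proposition}

The hypothesis \eqref{e.map} enters the proof only through the next lemma.

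\begin{lemma}\label{l.two}
There exists $c\in(0,1]$ such that, with $\delta:=c/A$, for any interior ball $B$, ball $U\subset Y$,
Borel set $E\subset U$ and $t\ge2$,
$$\min\{\omega_B(E),\ \omega_B(Y\setminus tU)\}\le C\left[\frac{\nu(E)}{\nu(tU)}\right]^\delta .$$
\end{lemma}

\begin{proof}
By the inner regularity of $\omega_B$, we may assume that $E$ is compact and nonempty. Given $\epsilon>0$, choose
$f\in C_c(Y)$ with $\mathbf 1_E\le f\le\mathbf 1_U$ and $\int f\,d\nu\le\nu(E)+\epsilon$. Let
$\phi_{y,r}:=\max\{1-d(y,\cdot)/r,0\}$ and
$$f_r(y):=\frac{\int f\phi_{y,r}\,d\nu}{\int\phi_{y,r}\,d\nu},\qquad h:=\sup_{r>0}f_r .$$
By doubling, $f_r$ is $(C/r)$-Lipschitz. Also, $f_r\to f$ uniformly as $r\to0$. Thus the family $\{f_r\}_{r>0}$ is
equicontinuous, $h$ is continuous, and $h=1$ on $E$. Doubling also gives $h\sim Mf$, so
$\|\log h\|_{\BMO(Y)}\le C$ by Lemma \ref{l.known}(iii).

If $y\notin tU$ and $B(y,r)$ meets $U$, then $tU\subset B(y,4r)$. Therefore, for some constant $C_0\ge1$,
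$$h\le C_0\frac{\nu(E)+\epsilon}{\nu(tU)}=:e^{-s}\qquad\text{on }Y\setminus tU .$$
It suffices to bound the minimum in the statement by $Ce^{-\delta s}$ and to let $\epsilon\to0$.
This bound is trivial for $s\le0$. For $s>0$, the function $u:=\max\{s+\log h,0\}$ belongs to $C_c(Y)$,
equals $s$ on $E$, vanishes off $tU$, and satisfies $\|u\|_{\BMO(Y)}\le C$. Hence
$\|u\circ g\|_{\BMO(\cX)}\le CA$. The inequality $|u\circ g-(u\circ g)_B|\ge s/2$ holds throughout at least one of the sets
$g^{-1}(E)$ and $g^{-1}(Y\setminus tU)$. The required bound now follows from Lemma \ref{l.known}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.core}]
We begin with (i). Cover $tB^*$ by at most $C_t$ balls $U$ of radius $\rho_B/4$ centered in $tB^*$.
For each of them, $\nu(B^*)\le C_t\nu(2U)$, and \eqref{e.min} gives $\omega_B(2U)\le1/2$. Thus
$\omega_B(E\cap U)\le\omega_B(Y\setminus2U)$, and Lemma \ref{l.two} yields
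$\omega_B(E\cap U)\le C[\nu(E)/\nu(2U)]^\delta$. Summing over $U$ proves (i).

For (ii), note that $\omega_{B'}\le\Lambda\omega_B$. Let $U$ be whichever of the two cores has the smaller
radius. In both cases, $\omega_B(U)>1/(2\Lambda)$. By Lemmas \ref{l.two} and \ref{l.known}(ii),
$$\min\{\omega_B(U),\ \omega_B(Y\setminus tU)\}\le Ct^{-\kappa\delta}<\frac1{2\Lambda}$$
when $t:=e^{C_\Lambda A}$ and $C_\Lambda$ is large. Hence $\omega_B(Y\setminus tU)<1/(2\Lambda)$, and so both
$\omega_B(tU)$ and $\omega_{B'}(tU)$ exceed $1/2$. Applying \eqref{e.min} to $B$ and to $B'$, we obtain (ii).

For (iii), let $E_j:=g(B_j\cap\cX_0)\cap B_j^*$. Every Borel set containing $E_j$ has $\omega_{B_j}$-measure
greater than $1/2$. By (i) with $t=1$, we have $\nu(B_j^*)\le e^{CA}\nu(E_j)$. Since the balls $B_j$ are disjoint,
$\sum_j\mathbf 1_{E_j}\le N(\cdot,\bigcup_jB_j)$, and \eqref{e.pack} follows.
\end{proof}

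\begin{remark}
If $\cX\subset\rn$, $Y=\rn$ and $g$ is injective, then \eqref{e.pack} gives
$$\sum_j|B_j|\left[|B_j|^{-1/n}\rho_{B_j}\right]^n\le e^{CA}\Big|g\Big(\bigcup_jB_j\Big)\Big| .$$
The left-hand side is the sum in \eqref{e.jnc} for $p=n$ and $\alpha=1/n$, with balls for cubes and with
the median oscillation of $g$ for the mean oscillation.
\end{remark}

\section{BMO-homeomorphisms of doubling spaces}\label{s3}

In this section, we characterize the homeomorphisms between doubling spaces which preserve $\BMO$.
Here constants may also depend on $A$ and on the number $\lambda$ below.

\begin{definition}\label{d.adm}
A metric space $Y$ is \emph{admissible} if there exists $\lambda\ge1$ such that, for any $y,y'\in Y$,
\begin{itemize}
\item[(i)] some connected set of diameter at most $\lambda d(y,y')$ contains $y$ and $y'$;
\item[(ii)] for any $0<R<\diam(Y)/\lambda$, some connected set $\Gamma\ni y$ satisfies
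$\diam\Gamma\ge R$ and $\dist(y',\Gamma)\ge d(y,y')/\lambda$.
\end{itemize}
\end{definition}

\begin{remark}\label{r.llc}
Segments and rays show that $\rn$ is admissible for every $n\ge1$. Recall that $Y$ is \emph{linearly locally
connected} if there exists $\lambda_0\ge1$ such that, for each ball $U$, any two points of $U$ lie in a continuum
inside $\lambda_0U$, and any two points outside $U$ lie in a continuum outside $\lambda_0^{-1}U$.
Such a space is admissible. Indeed, (i) is clear. For (ii), let $R<\diam(Y)/6$ and $a:=d(y,y')$. Choose $w$ with
$d(w,y')=a/2$ if $a\ge2R$, and with $d(w,y')\ge3R$ otherwise. Then $d(w,y)\ge R$, and $y$ can be joined to $w$
outside $B(y',a/(2\lambda_0))$.
\end{remark}

A homeomorphism $g$ is \emph{quasisymmetric} if there exists a homeomorphism $\eta$ of $[0,\infty)$ such that
$d(x,x')\le t\,d(x,x'')$ implies $d(g(x),g(x'))\le\eta(t)\,d(g(x),g(x''))$.

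\begin{theorem}\label{t.metric}
Let $(X,d,\mu)$ and $(Y,d,\nu)$ be doubling spaces, with $Y$ admissible, and let $g:X\to Y$ be a homeomorphism.
The following statements are equivalent.
\begin{itemize}
\item[\rm(i)] Preimages of null sets are null, and $u\circ g\in\BMO(X)$ for any $u\in\BMO(Y)$.
\item[\rm(ii)] There exists $A\ge1$ such that $\|u\circ g\|_{\BMO(X)}\le A\|u\|_{\BMO(Y)}$ for any $u\in C_c(Y)$.
\item[\rm(iii)] The map $g$ is quasisymmetric, and there exist $C,\delta>0$ such that, for any ball $B\subset X$
and Borel set $F\subset B$,
\begin{equation}\label{e.ainf}
\frac{\mu(F)}{\mu(B)}\le C\left[\frac{\nu(g(F))}{\nu(g(B))}\right]^\delta .
\end{equation}
\end{itemize}
If $Y$ is unbounded, then $\eta$, $C$ and $\delta$ in {\rm(iii)} depend only on $A$, $\lambda$ and the doubling constants.
\end{theorem}

Both spaces are connected, so points have measure zero by Lemma \ref{l.known}(ii). Thus (ii) says exactly that $g$ is a
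$\BMO$-map. The following lemma passes from medians to diameters: the image of a connected set
which crosses an annulus can neither stay far from the core nor be much smaller than it.

\begin{lemma}\label{l.cross}
Assume Theorem \ref{t.metric}{\rm(ii)}. If $B\subset X$ is a ball and $K\subset X$ is a connected set which meets
both $B$ and $X\setminus2B$, then
$$\dist(y_B,g(K))\ls\rho_B\ls\diam g(K).$$
\end{lemma}

\begin{proof}
Write $B=B(x,r)$ and fix $y_0\in Y$. For a ball $D\subset X$, let
$$R(D):=\rho_D+d(y_D,y_0)\qquad\text{and}\qquad s(D):=\frac{\rho_D}{R(D)} .$$
If $\tau\le R(D)\le2\tau$, then $D^*\subset B(y_0,2\tau)$ and, by Lemma \ref{l.known}(ii),
$s(D)^Q\nu(B(y_0,2\tau))\ls\nu(D^*)$. We apply \eqref{e.pack}, with $N\le1$, to each dyadic range of $R$.
It follows that, for $0<a\le b$ and pairwise disjoint balls $\{D_j\}_j$,
\begin{equation}\label{e.log}
\sum_{\{j:\ a\le R(D_j)\le b\}}s(D_j)^Q\ls1+\log\frac ba .
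\end{equation}

Let $m$ be a positive integer. Since $K$ is connected, for each $i\in\{1,\ldots,2^m\}$ it contains a point $z_i$ with
$d(z_i,x)=(1+i2^{-m})r$. For $0\le k\le m$, put
$$D_{k,i}:=B(z_i,2^{-k}r)\qquad\text{and}\qquad R_{k,i}:=R(D_{k,i}).$$
By Proposition \ref{p.core}(ii),
$|R_{k,i}-R_{k+1,i}|\ls\min\{\rho_{D_{k,i}},\rho_{D_{k+1,i}}\}$. Hence, for some constant $C_1$,
\begin{equation}\label{e.step}
\frac1{C_1}\le\frac{R_{k+1,i}}{R_{k,i}}\le C_1\qquad\text{and}\qquad
\left|\log\frac{R_{k+1,i}}{R_{k,i}}\right|\ls s(D_{k,i}).
\end{equation}

We claim that, if $0<a\le b$ and the interval $[a,b]$ lies between $R_{0,i}$ and $R_{m,i}$ for every $i$,
then $b\ls a$, with a constant independent of $m$ and $y_0$.
Let $s_{k,i}:=s(D_{k,i})$ if $a/C_1\le R_{k,i}\le C_1b$, and $s_{k,i}:=0$ otherwise.
The segments with endpoints $R_{k,i}$ and $R_{k+1,i}$, $0\le k<m$, cover $[a,b]$. Keeping only those which meet $[a,b]$,
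we deduce from \eqref{e.step} that
\begin{equation}\label{e.tel}
\log\frac ba\ls\sum_{k=0}^{m-1}s_{k,i},\qquad\forall\,i .
\end{equation}
For fixed $k$, the balls $D_{k,i}$ with $i$ in one residue class modulo $2^{m-k+1}$ are pairwise disjoint,
because their centers are at least $2^{1-k}r$ apart. Applying \eqref{e.log} to each class, we find that
$$2^{-m}\sum_{i=1}^{2^m}s_{k,i}^Q\ls2^{-k}\left(1+\log\frac ba\right).$$
Averaging \eqref{e.tel} over $i$ and using the H\"older inequality, we obtain
$$\log\frac ba\ls\sum_{k=0}^\infty2^{-k/Q}\left(1+\log\frac ba\right)^{1/Q}.$$
Since $Q>1$, the claim follows.

It remains to locate the two ends of the chains. The balls $B$ and $D_{0,i}$ lie in $3B$ and have measure comparable
to $\mu(3B)$. By Proposition \ref{p.core}(ii), there exists a constant $C_2$ such that
\begin{equation}\label{e.top}
\rho_{D_{0,i}}\ge\rho_B/C_2\qquad\text{and}\qquad\rho_{D_{0,i}}+d(y_{D_{0,i}},y_B)\le C_2\rho_B .
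\end{equation}
Next, $g$ is uniformly continuous on $3B$. Thus, given $\epsilon>0$, for all large $m$ and all $i$ we have
$g(D_{m,i})\subset B(g(z_i),\epsilon)$. Then, by \eqref{e.min},
\begin{equation}\label{e.bottom}
|R_{m,i}-d(g(z_i),y_0)|<5\epsilon .
\end{equation}

For the first inequality of the lemma, take $y_0:=y_B$, $a:=C_2\rho_B$ and $b:=\frac12\dist(y_B,g(K))$.
For the second, take $y_0\in g(K)$, $a:=2\diam g(K)>0$ and $b:=\rho_B/C_2$. In each case, either $b<a$, or
\eqref{e.top} and \eqref{e.bottom} show that the claim applies for large $m$. So $b\ls a$ in both cases, which
proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.metric}]
Assume (i). A sequence which converges in $\BMO$ has, after the subtraction of constants, a subsequence which
converges almost everywhere. Thus $u\mapsto u\circ g$ has a closed graph, and (ii) follows.

Assume (ii). We first show that there exists a constant $t\ge1$ such that
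\begin{equation}\label{e.incl}
g(B)\subset tB^*\qquad\text{for any ball }B\subset X .
\end{equation}
Suppose that $\diam g(2B)<\diam(Y)/\lambda$, and let $x\in B$. By Definition \ref{d.adm}(ii), there exists a connected
set $\Gamma\ni g(x)$ which is not contained in $g(2B)$ and satisfies $d(g(x),y_B)\le\lambda\dist(y_B,\Gamma)$.
Lemma \ref{l.cross}, with $K:=g^{-1}(\Gamma)$, gives $d(g(x),y_B)\ls\rho_B$. If $Y$ is unbounded, this covers all balls.
If $Y$ is bounded, then $X$ is compact, and it covers all balls of radius less than some $r_0>0$.
The remaining balls have measure comparable to $\mu(X)$. Since $X$ is itself a ball,
Proposition \ref{p.core}(ii) bounds the radii of their cores from below, and \eqref{e.incl} holds with a $t$
which may depend on $g$.

Now let $d(x,x')\le d(x,x'')=:2r$, with $r>0$, and let $B:=B(x,r)$. Let $\Gamma$ be the set given by
Definition \ref{d.adm}(i) for $g(x)$ and $g(x'')$. Then $g^{-1}(\Gamma)$ meets $B$ and $X\setminus2B$.
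By \eqref{e.incl}, Proposition \ref{p.core}(ii) and Lemma \ref{l.cross},
$$d(g(x),g(x'))\ls\rho_{3B}\ls\rho_B\ls\diam\Gamma\ls d(g(x),g(x'')).$$
This means that $g$ is weakly quasisymmetric. A weakly quasisymmetric embedding of a connected doubling metric
space into a doubling metric space is quasisymmetric, quantitatively; see \cite[Theorem 10.19]{H}.
Finally, $\nu(g(B))\ls\nu(B^*)$ by \eqref{e.incl}, so Proposition \ref{p.core}(i) with $E:=g(F)$ gives \eqref{e.ainf}.
Thus (iii) holds.

Assume (iii); this implication follows Reimann's argument. By \eqref{e.ainf}, preimages of null sets are null.
For $B=B(x,r)$, let $R:=\sup_{x'\in B}d(g(x'),g(x))$ and $U:=B(g(x),2R)$. Then
$B(g(x),R/\eta(1))\subset g(B)\subset U$, and hence $\nu(g(B))\sim\nu(U)$. Let $\|u\|_{\BMO(Y)}=1$.
By \eqref{e.ainf} and Lemma \ref{l.known}(i) on $Y$,
$$\mu(\{x'\in B:\ |u(g(x'))-u_U|\ge s\})\ls\mu(B)e^{-c\delta s},\qquad\forall\,s>0 .$$
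Integrating in $s$, we conclude that, for any $u\in\BMO(Y)$,
\begin{equation}\label{e.conv}
\fint_B|u\circ g-u_U|\,d\mu\ls\|u\|_{\BMO(Y)} .
\end{equation}
This gives (i) and completes the proof of Theorem \ref{t.metric}.
\end{proof}

Recall that a space is \emph{Ahlfors $q$-regular} if its balls of radius $r$ have measure comparable to $r^q$.

\begin{corollary}\label{c.PI}
Let $X$ and $Y$ be complete unbounded Ahlfors $q$-regular spaces which support a weak $(1,p)$-Poincar\'e inequality for
some $1\le p<q$. A homeomorphism $g:X\to Y$ is a $\BMO$-map if and only if it is quasisymmetric.
In this case, $g^{-1}$ is also a $\BMO$-map. This applies, in particular, to $\rn$ with $n\ge2$ and to every
Carnot group other than $\mathbb R$.
\end{corollary}

\begin{proof}
Such spaces are Loewner and hence linearly locally connected; see \cite[Theorems 5.7 and 3.13]{HK2}.
By Remark \ref{r.llc} and Theorem \ref{t.metric}, a homeomorphic $\BMO$-map is quasisymmetric.
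Conversely, by \cite[Theorem 7.11]{HK2}, a quasisymmetric homeomorphism between such spaces pulls the measure back to
an absolutely continuous one whose density satisfies a reverse H\"older inequality.
Applied to $g^{-1}$, this gives \eqref{e.ainf}. The assertion on $g^{-1}$ follows because the inverse of a quasisymmetric map
is quasisymmetric.
\end{proof}

\begin{remark}\label{r.cusp}
Some connectivity assumption is needed in Theorem \ref{t.metric}. Let $Y:=\{(t,\pm t^2):\ 0\le t\le1\}$, with the distance
of $\mathbb R^2$ and the length measure, and let $g$ be its arc length parametrization. Then $g$ preserves
measure and maps each interval $I$ into a ball $U$ with $\nu(U)\ls|I|$. Hence \eqref{e.conv} holds, but $g$ is not
quasisymmetric at the cusp.
\end{remark}

\section{Measurable BMO-maps on Euclidean domains}\label{s4}

In this section, we drop the continuity of $g$. Let $n\ge2$ and let $\Omega\subset\rn$ be a domain. The inversion
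$x\mapsto x/|x|^2$ preserves $\BMO(\rn)$, so the natural target is now the unit sphere $\sn\subset\mathbb R^{n+1}$,
with the chordal distance and the surface measure $\nu$. Let $\pi:\rn\to\sn$ be the inverse stereographic projection.
A \emph{$K$-quasiconformal embedding} is a continuous injective map $G\in W^{1,n}_\loc(\Omega;\sn)$ such that
$|DG|^n\le K|J_G|$ almost everywhere, where $J_G$ is the Jacobian.

\begin{theorem}\label{t.meas}
Let $g:\Omega\to\rn$ be a Borel map which is injective on a Borel set of full measure. Then $g$ is a $\BMO$-map
if and only if $\pi\circ g$ agrees almost everywhere with a $K$-quasiconformal embedding for some $K$.
If $g$ has constant $A$, then one can take $K=e^{CA}$, where $C$ depends only on $n$.

In particular, any homeomorphism $g:\Omega\to\Omega'\subset\rn$ for which $u\mapsto u\circ g$ is bounded from $\BMO(\Omega')$
to $\BMO(\Omega)$ is quasiconformal.
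\end{theorem}

The proof needs two lemmas. The first turns the packing inequality into Sobolev regularity by discrete
convolutions, as in \cite{FHK}. It does not require injectivity.

\begin{lemma}\label{l.sob}
Let $G:\Omega\to\sn$ be a $\BMO$-map with constant $A$. Suppose that the Borel measure
$\mathfrak m(F):=\int_{\sn}N(y,F)\,d\nu(y)$ is finite on compact subsets of $\Omega$. Then preimages of null sets are null,
$G\in W^{1,n}_\loc(\Omega;\sn)$ and, for some $C$ depending only on $n$,
\begin{equation}\label{e.dist}
0<|DG|^n\le e^{CA}|J_G|\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from Proposition \ref{p.core}(i). Let $V$ be a ball with $\overline V\subset\Omega$, and let
$r>0$ be small. Take a maximal $r$-separated set $\{x_j\}_j$ in $\rn$ and a smooth partition of unity $\{\varphi_j\}_j$
subordinate to the balls $B_j:=B(x_j,2r)$, with $|\nabla\varphi_j|\le C/r$. We keep only those $j$ for which $B_j$ meets $V$, and
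define
$$G_r:=\sum_j\varphi_j\,y_{B_j}:\ V\to\mathbb R^{n+1}.$$
If $B_i$ meets $B_j$, then both lie in $3B_j$, and Proposition \ref{p.core}(ii) gives
$|y_{B_i}-y_{B_j}|\le e^{CA}\rho_{B_j}$. Since $\sum_i\nabla\varphi_i=0$ on $V$, we have
$|DG_r|\le e^{CA}\rho_{B_j}/r$ on $V\cap B_j$. Moreover, $\rho_{B_j}\le4$, so $\rho_{B_j}^n\le C\nu(B_j^*)$.
The balls $B_j$ split into at most $C$ disjoint families. Hence, by \eqref{e.pack},
$$\int_V|DG_r|^n\le e^{CA}\sum_j\rho_{B_j}^n\le e^{CA}\,\mathfrak m(\{x:\ \dist(x,V)\le4r\}).$$

Let $x\in V$ be a Lebesgue point of $G$ and let $\epsilon>0$. For small $r$, each $B_j$ containing $x$ satisfies
$\omega_{B_j}(B(G(x),\epsilon))>1/2$, and so $|G_r(x)-G(x)|<3\epsilon$ by \eqref{e.min}. Thus $G_r\to G$ boundedly
almost everywhere. By weak compactness, $G\in W^{1,n}(V;\sn)$ and
\begin{equation}\label{e.energy}
\int_V|DG|^n\le e^{CA}\,\mathfrak m(\overline V).
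\end{equation}

Up to a null set, $\Omega$ is a countable union of Borel sets on which the Sobolev map $G$ is Lipschitz. Let $\Omega_1$ be
the intersection of this union with the set $\cX_0$ used to define $N$. By the area formula \cite[3.2.5]{F},
for any nonnegative Borel function $h$,
\begin{equation}\label{e.area}
\int_\Omega h|J_G|=\int_{\sn}\ \sum_{x\in\Omega_1\cap G^{-1}(y)}h(x)\,d\nu(y).
\end{equation}
Therefore the absolutely continuous part of $\mathfrak m$ has density $|J_G|$. Differentiating \eqref{e.energy}, we obtain the
upper bound in \eqref{e.dist}. By \eqref{e.area}, the set $\Omega_1\cap\{J_G=0\}$ has a null image and hence is null.
This gives the lower bound.
\end{proof}

The folding $x\mapsto(|x_1|,x_2,\ldots,x_n)$ is a $\BMO$-map whose Jacobian changes sign.
The second lemma shows that injectivity excludes this.

\begin{lemma}\label{l.sign}
If a $\BMO$-map $G:\Omega\to\sn$ is injective on a Borel set of full measure, then either $J_G>0$ almost everywhere or
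$J_G<0$ almost everywhere.
\end{lemma}

\begin{proof}
Take this set as $\cX_0$. Then $N\le1$, so Lemma \ref{l.sob} applies. Being in $W^{1,n}_\loc$, the map $G$ has an approximate
limit at $\mathcal H^{n-1}$-almost every point; see \cite[Sections 4.7 and 4.8]{EG}. Let $x$ be such a point, and let $y\in\sn$ be the limit.
We claim that $P:=\{J_G>0\}$ has density $0$ or $1$ at $x$.

For positive integers $k$, let
$$v_k:=\min\left\{1,\ \frac1k\log^+\frac1{|G-y|}\right\}.$$
Then $v_k\to0$ almost everywhere. By \eqref{e.dist}, \eqref{e.area} and injectivity,
$$\int_\Omega|\nabla v_k|^n\le\frac{e^{CA}}{k^n}\int_{\{|\zeta-y|>e^{-k}\}}\frac{d\nu(\zeta)}{|\zeta-y|^n}\le e^{CA}k^{1-n}.$$
Thus $v_k\to0$ in $W^{1,n}_\loc(\Omega)$. Let $\{G_l\}_l$ be mollifications of $G$, with values in $\mathbb R^{n+1}$.
By the Fubini theorem, after passing to subsequences, we find a ball $V$ centered at $x$, with $\overline V\subset\Omega$, such that
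$v_k\to0$ and $G_l\to G$ in $W^{1,n}(\partial V)$. Since $\partial V$ has dimension $n-1$, both convergences are uniform on
$\partial V$ by the Morrey embedding. In particular, $v_k<1$ on $\partial V$ for some $k$. Hence there exists
$\epsilon\in(0,1)$ such that $|G_l-y|>\epsilon$ on $\partial V$ for all large $l$.

Let $\beta$ be a smooth $(n-1)$-form on $\mathbb R^{n+1}$ with compact support in $\{|\zeta-y|<\epsilon\}$. By the Stokes
theorem, $\int_VG_l^*(d\beta)=0$ for large $l$. The $n\times n$ minors of $DG_l$ converge in $L^1(V)$, and $G_l\to G$ almost
everywhere. Letting $l\to\infty$ and using \eqref{e.area}, we obtain
$$0=\int_VG^*(d\beta)=\int_{\sn}\sigma\,d\beta,\qquad\text{where}\quad
\sigma(\zeta):=\sum_{z\in V\cap\Omega_1\cap G^{-1}(\zeta)}\sgn J_G(z).$$
Hence $\sigma$ is almost everywhere constant on the cap $W:=\{\zeta\in\sn:\ |\zeta-y|<\epsilon\}$. By injectivity,
$\sgn J_G=\sigma\circ G$ on $V\cap\Omega_1$. Since preimages of null sets are null, $\sgn J_G$ is almost everywhere constant on
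$V\cap G^{-1}(W)$. This set has density $1$ at $x$, which proves the claim.

By the claim, the measure-theoretic boundary of $P$ in $\Omega$ is $\mathcal H^{n-1}$-null. Federer's criterion
\cite[4.5.6 and 4.5.11]{F} states that a set whose measure-theoretic boundary has locally finite $\mathcal H^{n-1}$-measure has
locally finite perimeter, equal to that measure. Thus the distributional gradient of $\mathbf 1_P$ vanishes in $\Omega$.
Since $\Omega$ is connected and $J_G\ne0$ almost everywhere, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.meas}]
We use three classical facts from \cite{R,RR,J1}. Composition with $\pi$ is bounded from $\BMO(\sn)$ to $\BMO(\rn)$;
M\"obius transformations preserve $\BMO(\rn)$; and a quasiconformal homeomorphism between domains of $\rn$ induces a
bounded operator between their $\BMO$ spaces. Since the image of an embedding of $\Omega$ omits a point of $\sn$,
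the last two facts give the sufficiency.

Now let $g$ be a $\BMO$-map with constant $A$, and let $G:=\pi\circ g$. If $u$ is continuous on $\sn$, then $u\circ\pi$ is, up to an
additive constant, a uniform limit of functions in $C_c(\rn)$. Hence $G$ is a $\BMO$-map with constant $CA$.
By Lemmas \ref{l.sob} and \ref{l.sign}, after a reflection of $\sn$ if necessary,
$$G\in W^{1,n}_\loc(\Omega;\sn)\qquad\text{and}\qquad0<|DG|^n\le e^{CA}J_G\quad\text{almost everywhere.}$$
A $W^{1,n}$ map into a closed oriented $n$-manifold whose Jacobian is positive almost everywhere has a continuous
representative \cite{GHP}. This representative is a nonconstant quasiregular map. By Reshetnyak's theorems, it is open
and sends null sets to null sets; see \cite[Section I.4]{Ri}. If it took the same value at two points, the images of
disjoint neighborhoods of these points would share a nonempty open set. Almost every point of that set would then have
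two preimages in the set of full measure on which $G$ is injective, which is impossible.
So $G$ is an $e^{CA}$-quasiconformal embedding.

The last assertion follows from $\|u\|_{\BMO(\Omega')}\le\|u\|_{\BMO(\rn)}$ and the conformality of $\pi$.
This completes the proof of Theorem \ref{t.meas}.
\end{proof}

\begin{remark}
\begin{itemize}
\item[(i)] The exponential order is sharp. For an integer $L\ge2$, the map $x\mapsto(Lx_1,x_2,\ldots,x_n)$ has $K=L^{n-1}$.
It sends a cube to a row of $L$ congruent cubes, over which the means of $u$ differ by at most $C\|u\|_{\BMO(\rn)}\log L$.
Hence it has constant $A\le C\log L$.
\item[(ii)] The equality of the dimensions matters. The Hilbert curve $(0,1)\to\mathbb R^2$ is injective off a null set, carries length
to area on the unit square, and is $\frac12$-H\"older continuous. It is a $\BMO$-map by the argument of Remark \ref{r.cusp},
but it is not an embedding.
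\end{itemize}
\end{remark}

\section{The localized BMO space and $A_\infty$ weights}\label{s5}

In this section, we give two consequences for a homeomorphism $g$ of $\rn$, $n\ge2$. For such a map,
quasiconformality and quasisymmetry are equivalent; see \cite[Chapter 11]{H}. Goldberg's space $\bmo(\rn)$ \cite{G}, which is
a limit case of the spaces in \cite{SXY}, can be normed by
$$\|u\|_{\bmo(\rn)}:=\|u\|_{\BMO(\rn)}+\sup_{x\in\rn}\fint_{B(x,1)}|u| .$$

\begin{proposition}\label{p.bmo}
The estimate $\|u\circ g\|_{\bmo(\rn)}\ls\|u\|_{\bmo(\rn)}$ holds for all $u\in C_c(\rn)$ if and only if $g$ is quasiconformal and
$$\inf_{x\in\rn}\diam g(B(x,1))>0 .$$
In this case, the estimate holds for all $u\in\bmo(\rn)$.
\end{proposition}

\begin{proof}
Assume the estimate. Let $U$ be a ball of radius $1$, and let $\psi$ be a $1$-Lipschitz function with
$\mathbf 1_U\le\psi\le\mathbf 1_{2U}$. For $u\in C_c(\rn)$, the mean oscillation of $\psi(u-u_U)$ on a ball of radius $r<1$ is at
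most $C[1+r\log(2/r)]\|u\|_{\BMO(\rn)}$, and its $L^1$ norm is at most $C\|u\|_{\BMO(\rn)}$. Therefore
$$\|u\circ g\|_{\BMO(g^{-1}(U))}\ls\|\psi(u-u_U)\|_{\bmo(\rn)}\ls\|u\|_{\BMO(\rn)} .$$
By Theorem \ref{t.meas}, $g$ is $K$-quasiconformal on $g^{-1}(U)$ with $K$ independent of $U$, and hence on $\rn$.
Next, let $a:=\diam g(B(x,1))$ and $u(y):=\log^+(1/\max\{a,|y-g(x)|\})$. Then $\|u\|_{\bmo(\rn)}\ls1$ and
$u\circ g=\log^+(1/a)$ on $B(x,1)$. So $a$ is bounded from below.

Conversely, let $g$ satisfy both conditions. By Corollary \ref{c.PI} and Theorem \ref{t.metric}, \eqref{e.conv} holds.
When $B$ has radius $1$, the radius of the ball $U$ in \eqref{e.conv} is bounded from below, and so
$|u_U|\ls\|u\|_{\bmo(\rn)}$. This proves the estimate on $\bmo(\rn)$.
\end{proof}

Uchiyama \cite{U} related quasiconformality to the invariance of the Muckenhoupt class $A_\infty$.
Here, too, no differentiability has to be assumed.

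\begin{proposition}\label{p.weight}
Suppose that, for any $w\in A_\infty$, the measure $F\mapsto\int_{g(F)}w$ has a density in $A_\infty$.
Then $g$ is quasiconformal.
\end{proposition}

\begin{proof}
Let $J$ be the density which corresponds to $w=1$. It is positive almost everywhere, so preimages of null sets are null.
The density which corresponds to a general $w$ is $(w\circ g)J$. Given $u\in\BMO(\rn)$, Lemma \ref{l.known}(i) shows that
$w:=e^{\epsilon u}\in A_\infty$ for small $\epsilon>0$. Since logarithms of $A_\infty$ weights belong to $\BMO(\rn)$,
$$\epsilon\,u\circ g=\log[(w\circ g)J]-\log J\in\BMO(\rn).$$
Thus Theorem \ref{t.metric}(i) holds, and $g$ is quasisymmetric.
\end{proof}

\begin{remark}
We do not know whether Theorem \ref{t.meas} extends to measurable injective maps between the spaces of
Corollary \ref{c.PI}. Nor do we know whether a homeomorphism of $\rn$ which preserves the space defined by \eqref{e.jnc},
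with $\alpha=0$ and $1<p<\infty$, must be quasiconformal.
\end{remark}

\end{document}
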